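# Sorting X + Y in O(n² log log n) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two lists $X,Y$ of $n$ real numbers, we sort all $n^2$ sums $x+y$ in $O(n^2\log\log n)$ expected time. The algorithm is always correct, and it only adds, subtracts and compares real numbers. Fredman showed in 1976 that $O(n^2)$ comparisons suffice, but it has remained open whether any algorithm runs in $o(n^2\log n)$ time.

## 1. Introduction

Fredman [7] studied sorting when the order is known to lie in a restricted family. Two cases have received the most attention.

In the first, the order extends a known partial order $P$. Kahn and Saks [14] showed that $O(\log e(P))$ comparisons suffice, where $e(P)$ is the number of linear extensions. Van der Hoog and Rutschmann [13], Haeupler et al. [9] and Rutschmann [18] made the running time optimal as well.

In the second, which Fredman attributes to Berlekamp, the items are the sums $x_i+y_j$. This is *sorting $X+Y$*, Problem 41 of The Open Problems Project [3]. The known bounds for real inputs are as follows.

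| Source | Comparisons | Running time |
|---|---|---|
| Harper, Payne, Savage and Straus [12] | $O(n^2\log n)$ | $O(n^2\log n)$ |
| Fredman [7] | $O(n^2)$ | decision tree only |
| Lambert [17]; Steiger and Streinu [19] | $O(n^2)$ | $O(n^2\log n)$ |
| Kane, Lovett and Moran [15] | $O(n\log^2 n)$ linear tests | decision tree only |
| **This paper** | $O(n^2\log\log n)$ linear tests | **$O(n^2\log\log n)$ expected** |

The algorithms for partial orders do not help directly. The order given by monotonicity of rows and columns has $2^{\Theta(n^2\log n)}$ linear extensions. Faster general-purpose sorting is known for integers that fit in a machine word [11], and for machines with a floor function and unit-cost arithmetic on unbounded integers [10]. Neither applies to the standard real RAM.

A preprint [21] claims $O(n^2)$ time, but its algorithm does not meet that bound. On $X=Y=\{0,\dots,n-1\}$, while inserting row $i$, it steps over every earlier sum larger than $i$. This takes $\Theta(n^3)$ comparisons in total.

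**Theorem 1.** Let $X$ and $Y$ be sorted lists of real numbers, and let $N=|X||Y|$. A Las Vegas algorithm sorts the $N$ sums $x_i+y_j$ in $O(N\log\log N)$ expected time. Its only operations on real numbers are addition, subtraction and comparison. In particular, two arbitrary lists of length $n$ can be handled in $O(n^2\log\log n)$ expected time.

The output has size $N$, so the bound is optimal up to a factor of $O(\log\log N)$. The theorem has several immediate consequences, all with expected time bounds.

- For fixed $k\ge2$, the $k$-fold sums of $k$ lists of length $n$ can be sorted in $O(n^k\log\log n)$ time.
- Two $n$-term polynomials with real exponents can be multiplied, with terms sorted and collected, in $O(n^2\log\log n)$ operations.
- The pairwise $\ell_1$ or $\ell_\infty$ distances of $n$ points in fixed dimension can be sorted in $O(n^2\log\log n)$ time. The norm is a maximum of $O(1)$ linear forms, so one sorts the differences under each form, filters, and merges.

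**Outline.** We sort a random sample of $N/\operatorname{polylog}N$ sums and then locate every other sum in the sample. If we knew the local spacing of the sample near $x_i+y_j$, we could round $x_i$ and $y_j$ at that scale and consult a hash table. There are two obstacles.

First, the spacing may take polynomially many very different values, so a binary search for the right scale costs $\Theta(\log N)$. We prove that each row and column has a list of polylogarithmically many scales, and that these lists serve almost all sums (Section 3). The lists can be learned by sampling and searched in $O(\log\log N)$ steps (Section 4).

Second, the machine cannot round. We show that most of the relevant near-coincidences among sums are explained by a small set of rows. The set is small enough for exact linear algebra, which produces integer labels that replace rounding (Section 5).

## 2. Model and conventions

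The machine has real registers, which support copying, addition, subtraction, comparison and the constant $1$. It also has words of $\Theta(\log N)$ bits, with the usual integer arithmetic, indirect addressing and random words. Information passes from reals to words only through comparisons. In particular, sorting $N$ arbitrary reals takes $\Omega(N\log N)$ time in this model.

Let $I=\{1,\dots,n_1\}$ index $X$ and let $J=\{1,\dots,n_2\}$ index $Y$. An *entry* is a pair $q=(i,j)$. It has row $i$, column $j$ and *value* $s(q)=x_i+y_j$. A *line* is a row or a column. Logarithms are binary, and $L=\lceil\log N\rceil$. We assume that $N$ exceeds a suitable constant, and we make no attempt to optimize exponents of $L$.

**Short sides.** If $\min(n_1,n_2)<L^{10}$, we merge that many sorted lines in $O(N\log L)$ time. We may therefore assume that $n_1+n_2\le 2N/L^{10}$.

**Rare events.** We interleave our algorithm with mergesort and stop when either finishes. The worst-case time is then $O(NL)$. Events of probability $O(1/L)$ contribute only $O(N)$ to the expected time.

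**Ties.** Replace $x_i$ by $x_i+n_2i\,\varepsilon$ and $y_j$ by $y_j+j\varepsilon$. Store $a+b\varepsilon$ as the pair $(a,b)$ and compare pairs lexicographically. A fixed input has finitely many executions, and all of them agree with some sufficiently small real $\varepsilon>0$. We may thus assume that all values are distinct.

**Long division.** If $b>0$ and $|a|\le 2^kb$, then doubling and greedy subtraction give the bits of $\lfloor a/b\rfloor$ in $O(k+1)$ steps. We take floors of reals only in this way, and we pay for them. Fractions whose denominator is a power of two are handled by clearing denominators.

**Standard tools.** A static set of $O(L)$-bit keys can be stored in expected linear time with constant worst-case lookup time [8]. A uniformly random prime in $[N^{12},2N^{12}]$ can be generated in $O(L^{20})$ expected time, by rejection sampling and the primality test of [1]. This range contains $\Omega(N^{12}/L)$ primes.

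## 3. Few scales per line

The following lemma is the structural fact behind the algorithm. Its proof considers long sums, in a spirit similar to the pigeonhole argument of Kane, Lovett and Moran [15].

**Lemma 2.** Consider a matching on the entries. Give both entries of a matched pair $\{q,q'\}$ the *colour* $\lfloor\log|s(q)-s(q')|\rfloor$. Let $k$ be a positive integer. Suppose that in every line, each colour occurs on at most a $1/(4k^2)$ fraction of the entries. Then at most $12NL/k$ entries are matched.

*Proof.* Let $\varphi$ be the fraction of entries that are matched. Let $\Omega=I^k\times J^k$, so $|\Omega|=N^k$. For $\omega=(i_1,\dots,i_k;j_1,\dots,j_k)$, put
$$F(\omega)=\sum_a x_{i_a}+\sum_b y_{j_b}.$$
A *flag* is a triple $(\omega,a,b)$ such that $(i_a,j_b)$ is matched. Its colour is the colour of that entry. There are $\varphi k^2|\Omega|$ flags.

Replacing $(i_a,j_b)$ by its partner is an involution on flags. It has no fixed points and preserves colours. For a flag of colour $c$, it changes $F$ by an amount whose absolute value lies in $[2^c,2^{c+1})$.

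Call a flag *crowded* if $(i_{a'},j_{b'})$ has the same colour for some $(a',b')\ne(a,b)$. Choose a uniformly random flag and condition on $a,b,i_a,j_b$. The other indices are independent and uniform, and every other position $(a',b')$ involves at least one of them. Each such position therefore has the given colour with probability at most $1/(4k^2)$. So at most a quarter of the flags are crowded. It follows that at least $\varphi k^2|\Omega|/4$ orbits of the involution consist of two uncrowded flags.

For $c\in\mathbb Z$, define
$$V(\omega,c)=\bigl|\{\omega'\in\Omega:|F(\omega')-F(\omega)|<2^c\}\bigr|.$$
Call $c$ a *growth scale* of $\omega$ if $V(\omega,c+2)\ge2V(\omega,c-1)$. The function $V(\omega,\cdot)$ is nondecreasing and lies between $1$ and $N^k$. Thus $\omega$ has at most $kL$ growth scales in each residue class modulo $3$, and at most $3kL$ in total.

Consider an orbit of colour $c$ that joins $\omega$ and $\omega'$. The open intervals of radius $2^{c-1}$ around $F(\omega)$ and $F(\omega')$ are disjoint. Both lie within distance less than $2^{c+2}$ of either centre. Hence $c$ is a growth scale of whichever of $\omega,\omega'$ has the smaller value of $V(\cdot,c-1)$.

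Each $\omega$ has at most one uncrowded flag of each colour. Therefore
$$\varphi k^2|\Omega|/4\le 3kL\,|\Omega|,$$
which gives $\varphi\le12L/k$. ∎

## 4. The algorithm

The algorithm uses the following data structure, which we construct in Section 5.

**Proposition 3 (dictionary).** Let $R\subseteq I$ and $C\subseteq J$ be given as sorted arrays, and let $\delta>0$. Let $\mathcal P$ be a sorted array of $t$ pairwise disjoint intervals with lengths in $[\delta,2\delta]$, where $1\le t\le N$. There is a randomized structure with these properties.

1. Given $q\in R\times C$ by its array positions, it returns in $O(1)$ time either an interval of $\mathcal P$ containing $s(q)$, or "none".
2. Call $q$ a *miss* if $s(q)$ lies in an interval of $\mathcal P$ but the answer is "none". The expected number of misses and the expected construction time are both
$$O\bigl(|R||C|/L^7+tL^{250}\bigr).$$

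### 4.1 Splitters and hints

Put $K=L^{252}$ and $H=L^2$. Sample each entry independently with probability $1/K$, and add the smallest and largest entries. Sort the sampled values to obtain the *splitters* $z_1<\dots<z_S$. Call the remaining entries *ordinary*. *Block $a$* consists of the entries with values in $(z_a,z_{a+1})$.

With probability $1-O(1/N)$,
$$S\le 2N/K\quad\text{and every block has at most }3KL\text{ entries}.\tag{1}$$
The first claim is a Chernoff bound. For the second, a given run of $3KL$ consecutive values contains no splitter with probability at most $e^{-3L}$. From now on, fix splitters that satisfy (1). It suffices to find the block of every ordinary entry, since sorting the blocks then takes $O(N\log L)$ time.

Let $\operatorname{rk}(v)$ be the number of splitters that are at most $v$. A *hint* for $q$ is an integer within distance $H$ of $\operatorname{rk}(s(q))$. Two comparisons check whether an integer is a hint. Given a hint, binary search finds the block in $O(\log L)$ time.

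Let $u(q)$ be the distance from $s(q)$ to the nearest splitter. For $q$ in block $a$, put
$$\rho(q)=z_{a+H+1}-z_{a-H},$$
where $z_c=-\infty$ for $c<1$ and $z_c=+\infty$ for $c>S$.

Suppose an interval with endpoints $v\le v'$ contains $s(q)$ and has length less than $\rho(q)$. Then
$$\operatorname{rk}(v)\text{ or }\operatorname{rk}(v')\text{ is a hint for }q.\tag{2}$$
Indeed, if neither is a hint, then $v<z_{a-H}$ and $v'\ge z_{a+H+1}$.

### 4.2 Learning the scales

Call an ordinary entry $q$ *predictable* if, in its row or in its column, more than a $1/(4L^4)$ fraction of the entries $q'$ satisfy
$$u(q)\le u(q')\le2\rho(q).$$

**Lemma 4.** Only $O(N/L)$ ordinary entries are unpredictable.

*Proof.* Divide the blocks into groups of $H$ consecutive blocks, with the last group possibly smaller. In each group, take a maximal matching of unpredictable entries in which partners lie in different blocks. The unmatched unpredictable entries of a group lie in a single block. By (1), their total number is at most $3KL(S/H+1)=O(N/L)$.

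For a matched entry $q$, let $d(q)$ be the distance between its value and its partner's value. A splitter separates the two, and they lie in the same group. Hence $u(q)\le d(q)\le\rho(q)$.

Suppose some colour occurs on more than a $1/(4L^4)$ fraction of a line. Among the entries of that colour in that line, let $q$ minimize $u$. Each such entry $q'$ satisfies
$$u(q)\le u(q')\le d(q')<2d(q)\le2\rho(q).$$
Then $q$ is predictable, a contradiction. So Lemma 2 applies with $k=L^2$, and at most $12N/L$ entries are matched. ∎

In each line, draw $L^5$ independent uniform entries and compute their $u$-values by binary search. Sort all positive values obtained, together with $z_S-z_1$. Scan them in decreasing order. Keep the first, and keep each value that is less than half of the last value kept. After adding $0$, we have *radii*
$$0=r_0<r_1<\dots<r_\nu=z_S-z_1,\qquad r_{k+1}>2r_k.$$
Round each positive sampled value up to a radius, which at most doubles it. The *list* of a line consists of its rounded values. All of this takes $O((n_1+n_2)L^6)=O(N)$ time.

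Call an ordinary entry $q$ *covered* if the list of its row or its column contains a radius $\lambda$ with
$$u(q)\le\lambda\le4\rho(q).\tag{3}$$
A predictable entry is uncovered with probability at most $(1-1/(4L^4))^{L^5}\le e^{-L/4}$. By Lemma 4, the expected number of uncovered ordinary entries is $O(N/L)$.

### 4.3 Searching a list

We now search over scales, in the spirit of Willard's binary search on the levels of a trie [20]. We cannot store every splitter at every scale, so we store only the places where the clustering of splitters changes.

An *$r$-component* is a connected component of $\bigcup_a[z_a-r,z_a+r]$. Consecutive splitters lie in the same $r$-component exactly when their gap is at most $2r$. For $r>0$, cut each $r$-component from the left into disjoint intervals of length $r/16$, absorbing the remainder into the last one. These intervals are the *$r$-pieces*. Their lengths lie in $[r/16,r/8]$.

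**Observation 5.** Let $q$ be ordinary, with $s(q)$ in an $r$-piece. The rank of one endpoint of the piece is a hint for $q$ if either

- (a) $r\le4\rho(q)$, or
- (b) all splitters in the $r$-component of $s(q)$ lie on the same side of $s(q)$.

Part (a) follows from (2). In part (b), the endpoint on the other side has the same rank as $s(q)$.

Build a balanced binary tree of height $O(L)$ whose leaves are $(r_0,r_1],\dots,(r_{\nu-1},r_\nu]$. An internal node $T=(\alpha,\beta]$ has children $(\alpha,\mu]$ and $(\mu,\beta]$.

A $\beta$-component is *active at $T=(\alpha,\beta]$* if it contains at least two $\alpha$-components. For each positive $r\in\{\alpha,\mu,\beta\}$, let $\mathcal P(T,r)$ be the set of $r$-pieces inside active $\beta$-components. At a leaf we omit $\mu$.

**Lemma 6.** The families $\mathcal P(T,r)$ have total size $O(SL)$. They and the ranks of all their endpoints can be computed in $O(SL^2+\nu)=O(N)$ time.

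*Proof.* Say that a gap of length $g$ between consecutive splitters *belongs to* $(\alpha,\beta]$ if $2\alpha<g\le2\beta$. Each gap belongs to at most one node per level. The $r$-components used in $\mathcal P(T,r)$ are exactly those that contain an endpoint of a gap belonging to $T$. So there are $O(SL)$ components over all families.

An $r$-component has at most $32+16\sum g/r$ pieces, where the sum runs over its internal gaps. These gaps satisfy $g\le2r$. For a fixed gap, the sum of $g/r$ over all radii $r\ge g/2$ is at most $4$. Each radius is used by at most two nodes per level. The total number of pieces is therefore $O(SL)$.

Store the gap lengths in a balanced tree with subtree maxima. The $r$-component of a given splitter can then be found in $O(L)$ time. Sorting, removing duplicates and computing ranks cost $O(L)$ per component or piece. ∎

To *probe* $T$ for $q$ means to find, in each family $\mathcal P(T,r)$, the piece containing $s(q)$ if there is one. Call $T=(\alpha,\beta]$ *live* for an ordinary entry $q$ if $s(q)$ lies in an active $\beta$-component and $u(q)>\alpha$. A probe decides this: $T$ is live exactly when the probe finds a $\beta$-piece and no $\alpha$-piece.

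The root is live, and the parent of a live node is live. A live node satisfies $\alpha<u(q)\le\beta$, so two siblings cannot both be live. The live nodes therefore form a path starting at the root.

For a list $\Lambda$, let $\mathcal T(\Lambda)$ consist of the root and all nodes $(\alpha,\beta]$ that contain a member of $\Lambda$. This is a subtree with $O(L^6)$ nodes.

**Lemma 7.** Suppose $\lambda\in\Lambda$ satisfies (3). Let $T=(\alpha,\beta]$ be the deepest live node of $\mathcal T(\Lambda)$. Then probing $T$ finds a piece with an endpoint whose rank is a hint for $q$.

*Proof.* The probe finds a $\beta$-piece, and $\alpha<u(q)\le\lambda$. If $\beta\le\lambda$, apply Observation 5(a).

Otherwise $\alpha<\lambda<\beta$, so $T$ is internal. Its child containing $\lambda$ lies in $\mathcal T(\Lambda)$ and is not live. There are two cases.

*Case $u(q)\le\mu$.* The probe finds a $\mu$-piece. If $\mu\le\lambda$, apply Observation 5(a). If $\lambda<\mu$, then $(\alpha,\mu]$ is not live, although $u(q)>\alpha$. So the $\mu$-component of $s(q)$ contains just one $\alpha$-component, and $s(q)$ lies outside it. Apply Observation 5(b).

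*Case $u(q)>\mu$.* Then $\lambda>\mu$, so $(\mu,\beta]$ is not live. The $\beta$-component of $s(q)$ contains just one $\mu$-component, and $s(q)$ lies outside it. Apply Observation 5(b) to the $\beta$-piece. ∎

The deepest live node can be found with $O(\log L)$ probes. A node of $\mathcal T(\Lambda)$ is live exactly when its subtree contains the deepest live node. So probing the lower end of an edge tells us on which side of that edge to continue. Every binary tree with at least two nodes has an edge that leaves at most three quarters of the nodes on each side. Splitting recursively gives a search strategy of depth $O(\log L)$, which we precompute in $O(L^7)$ time per line.

### 4.4 Proof of Theorem 1

For each node $T$, let $R_T$ be the set of rows whose list $\Lambda$ has $T\in\mathcal T(\Lambda)$. Each such row stores its position in $R_T$. For each family $\mathcal P(T,r)$, build a dictionary on $R_T\times J$ with $\delta=r/16$, skipping empty families and empty rectangles. Do the same with rows and columns exchanged.

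Each line occurs in $O(L^6)$ of these sets, so the rectangles have total area $O(NL^6)$. By Proposition 3 and Lemma 6, the expected total construction time and the expected total number of misses are
$$O\bigl(NL^6/L^7+SL\cdot L^{250}\bigr)=O(N/L).$$

Now process each ordinary entry $q$ as follows.

1. Run the search strategies of its row and its column, using the dictionaries for the probes.
2. Probe the two resulting nodes, and check whether any of the $O(1)$ endpoint ranks found is a hint.
3. If so, use the hint to find the block of $q$. Otherwise, use binary search on all splitters.

This always finds the correct block. It takes $O(\log L)$ time, plus $O(L)$ if the full binary search is needed. By Lemma 7, that happens only if $q$ is uncovered or is a miss of some dictionary. The expected number of such entries is $O(N/L)$.

Finally, distribute the entries into their blocks and sort each block. The total expected time is $O(N\log L)=O(N\log\log N)$. ∎

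## 5. The dictionary

It remains to prove Proposition 3. By symmetry, assume that $m=|R|\le n=|C|$. In this section, rows, columns and entries are those of $R\times C$. Put
$$M=L^{120},\qquad\gamma=L^{-16}.$$

### 5.1 Thin rectangles

Suppose $m<M^2$. For each row and each interval, the entries with values in that interval occupy consecutive columns. Find all these ranges by binary search in $O(tmL)$ time.

Divide each row into runs of $L^7$ columns. For a run that lies entirely in one interval, store that interval. For every other run, store "none". The construction takes $O(mn/L^7+tmL)$ time. Each range has misses in at most two runs, so there are at most $2tmL^7\le2tL^{247}$ misses.

From now on, assume that $M^2\le m\le n$.

### 5.2 A few rows explain most near-coincidences

Let $G$ be a nonempty set of rows. Join columns $j$ and $j'$ if
$$|x_i+y_j-x_{i'}-y_{j'}|\le2\delta\quad\text{for some }i,i'\in G.$$
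Call the connected components of this graph *classes*.

An entry is *inside* if its value lies in an interval of $\mathcal P$. Partition the inside entries into *cells* according to their interval and the class of their column. Let $f(G)$ be the number of cells. It cannot increase when $G$ grows.

Two entries in the same interval but in different classes have different rows. Otherwise their columns would satisfy $|y_j-y_{j'}|\le2\delta$, and they would be joined.

**Lemma 8.** In $O(mL^{33})$ time we can choose a random nonempty $G$ such that, with $D=|G|$,
$$\mathbb E f(G)\le91\gamma mn+Mt,\qquad \mathbb E D=O(m/L^{87}),\qquad \mathbb E D^3=O(mn/L^{21}).$$

*Proof.* Put
$$\Delta=\min\Bigl\{\frac mM,\ 4\Bigl(\frac{mn}{\gamma M^2}\Bigr)^{1/3}\Bigr\}.$$
Choose a power of two $p$ with $\Delta+\sqrt m\le pm\le4(\Delta+\sqrt m)$. Since $\sqrt m\le m/M$, we have $p<1$. Start with one arbitrary row. Then add $L/\gamma^2=L^{33}$ independent *batches*, each of which contains every row independently with probability $p$.

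We have $pm=O(m/M)$. We also have $(pm)^3=O(mn/M)$, because $\Delta^3\le64mn/M$ and $m^{3/2}\le mn/M$. The variable $D-1$ is binomial with mean at most $L^{33}pm$. This gives both moment bounds.

To bound $f$, consider the potential
$$\Phi=\sum_{j\in C}\log|\text{class of }j|\ \in[0,nL].$$
None of its terms ever decreases. We claim that if $f>\gamma mn+Mt$ before a batch, then the batch increases $\Phi$ by at least $\gamma n/90$ in expectation.

*Forming digraphs.* Choose one entry from each cell. Within each interval, group the chosen entries into disjoint $M$-tuples, discarding fewer than $M$ entries. This gives $h\ge\gamma mn/M$ tuples. The entries of a tuple have distinct classes and distinct rows. Order each tuple by nondecreasing class size.

For each column $j$, define a digraph $A_j$ on the rows. Whenever $(i,j)$ precedes $(i',j')$ in a tuple, put the arc $i\to i'$ in $A_j$. If the batch contains both ends of this arc, then $j$ is joined to a different class at least as large as its own. Its term in $\Phi$ then grows by at least $1$.

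Each $A_j$ has no loops or repeated arcs, and its out-degrees are less than $M$. So it has at most $mM$ arcs. Over all $j$, a given row is the head of at most $nM$ arcs.

Call a pair $(j,i')$ *heavy* if $i'$ has in-degree greater than $\Delta M$ in $A_j$. Each column lies in at most $m/\Delta$ heavy pairs, and each row lies in at most $n/\Delta$. An arc $i\to i'$ of $A_j$ is *light* if $(j,i')$ is not heavy.

*Counting light arcs.* We show that at least half of the $h\binom M3$ triples within tuples contain a light arc. If $\Delta=m/M$, then all arcs are light. Otherwise, let $(i_1,j_1),(i_2,j_2),(i_3,j_3)$ be a triple, in tuple order, with no light arc. Then
$$(j_2,i_3),\qquad(j_1,i_3),\qquad(j_1,i_2)$$
are all heavy. The sequence $j_2,i_3,j_1,i_2$ determines the triple: the entry $(i_2,j_2)$ determines the tuple, and $j_1$ and $i_3$ identify the other two entries. So the number of such triples is at most
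$$n\cdot\frac m\Delta\cdot\frac n\Delta\cdot\frac m\Delta=\frac{\gamma mnM^2}{64}\le\frac{hM^3}{64}\le\frac h2\binom M3.$$

Let $\ell_j$ be the number of light arcs of $A_j$. Each arc lies in $M-2$ triples, so
$$\sum_j\ell_j\ge\frac{hM(M-1)}{12}\ge\frac{\gamma mnM}{18}.$$

*Hitting a light arc.* Fix $j$ with $\ell_j>0$. Let $Z$ count the light arcs of $A_j$ with both ends in the batch. Each row meets at most $(\Delta+1)M$ light arcs of $A_j$. Hence $\mathbb EZ=\ell_jp^2$ and
$$\mathbb EZ^2\le\ell_j^2p^4+2\ell_jp^2+2(\Delta+1)M\ell_jp^3.$$
We have $p^2\ge1/m$, $p\ge(\Delta+1)/m$ and $\ell_j\le mM$. Therefore
$$\Pr[Z>0]\ge\frac{(\mathbb EZ)^2}{\mathbb EZ^2}\ge\frac{\ell_j}{\ell_j+2m+2mM}\ge\frac{\ell_j}{5mM}.$$
Summing over $j$ proves the claim.

Let $\pi$ be the probability that $f>\gamma mn+Mt$ at the end. By monotonicity, this inequality holds before each batch with probability at least $\pi$. Thus
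$$nL\ge\frac L{\gamma^2}\cdot\pi\cdot\frac{\gamma n}{90},$$
so $\pi\le90\gamma$. Since $f\le mn$ always, the bound on $\mathbb Ef$ follows. ∎

### 5.3 Integer coordinates

We use the following standard sampling fact twice (compare [16]).

**Fact 9.** Assign a vector in a $d$-dimensional space to each element of a finite set, and draw $k$ independent uniform elements. The expected fraction of elements whose vector lies outside the span of the sampled vectors is at most $d/(k+1)$.

*Proof.* Among any $k+1$ vectors, at most $d$ lie outside the span of the others. Apply symmetry to $k+1$ independent draws. ∎

Choose $G$ by Lemma 8, and let $g=(x_i)_{i\in G}\in\mathbb R^D$.

**Columns.** Sort the values of $G\times C$. Link the columns of consecutive values that differ by at most $2\delta$. The components of this graph are exactly the classes.

Take a rooted spanning forest, and let $\hat\jmath$ be the root of column $j$. Each edge gives an equation $y_j=y_{j'}+x_{i'}-x_i+e$ with $i,i'\in G$ and $|e|\le2\delta$. Summing along the forest, we compute $a_j\in\mathbb Z^D$ and $e_j\in\mathbb R$ with
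$$y_j=y_{\hat\jmath}+\langle a_j,g\rangle+e_j,\qquad\|a_j\|_1\le2n,\qquad|e_j|\le2n\delta.$$
This takes $O(DnL)$ time.

**Rows.** Draw $\lceil mn/L^8\rceil$ independent uniform entries. Find their intervals by binary search, and sort the inside ones by cell. The *sample graph* is the bipartite graph on rows and cells that has one edge for each sampled inside entry. We store only the cells that have an edge.

Call an inside entry *attached* if its row and its cell are connected in the sample graph. Apply Fact 9 with the vector $\mathbf 1_{\text{row}}-\mathbf 1_{\text{cell}}$ for each inside entry, and with zero for the other entries. This gives
$$\mathbb E[\text{number of unattached inside entries}]\le L^8\bigl(m+\mathbb Ef(G)\bigr).\tag{4}$$

If sampled entries $(i,j)$ and $(i',j')$ share a cell, then $j$ and $j'$ have the same root. Hence
$$x_i=x_{i'}+\langle a_{j'}-a_j,g\rangle+e,\qquad|e|\le6n\delta.$$
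Take a spanning forest of the sample graph whose roots are rows, and let $\hat\imath$ be the root of row $i$. Summing along the forest, we compute $b_i\in\mathbb Z^D$ and $e'_i\in\mathbb R$ with
$$x_i=x_{\hat\imath}+\langle b_i,g\rangle+e'_i,\qquad\|b_i\|_1\le4mn,\qquad|e'_i|\le6mn\delta.$$
The work for the rows takes $O(mn/L^7+mD)$ time.

For $q=(i,j)$, call $(\hat\imath,\hat\jmath)$ its *root pair*, and put $v(q)=b_i+a_j$ and $e(q)=e'_i+e_j$. Then
$$s(q)=x_{\hat\imath}+y_{\hat\jmath}+\langle v(q),g\rangle+e(q),\qquad\|v(q)\|_1\le6N,\qquad|e(q)|\le8N\delta.\tag{5}$$

**Relations.** In each stored cell, choose one sampled entry as its *representative*. The cell of an attached entry $q$ has a representative $q^*$, and $q$ and $q^*$ have the same root pair. Put $w(q)=v(q)-v(q^*)$. By (5),
$$\langle w(q),g\rangle=s(q)-s(q^*)-e(q)+e(q^*),\qquad|\langle w(q),g\rangle|\le18N\delta.\tag{6}$$
Put $w(q)=0$ for all other entries.

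Draw $DL^8$ further independent uniform entries. Compute their vectors $w(q)$ and the numbers (6), in $O(D+L)$ time each. Let $W\subseteq\mathbb Q^D$ be the span of these vectors.

Call two entries *related* if they have the same root pair and their $v$-vectors differ by an element of $W$. Call $q$ *good* if it is attached and related to $q^*$. By Fact 9, in expectation at most $mn/L^8$ attached entries are not good. Together with (4) and Lemma 8, this gives
$$\mathbb E[\text{number of inside entries that are not good}]=O\bigl(mn/L^8+tL^{128}\bigr).\tag{7}$$

### 5.4 Replacing the reals by integers

The coordinates of $g$ may be arbitrarily large compared with $\delta$, so we cannot round them. The numbers in (6) are small, however. We replace $g$ by a vector of bounded size that reproduces those numbers and is otherwise random.

Integer surrogates for real inputs go back to Frank and Tardos [6], and have recently been used for 3SUM [5]. Here we need to preserve only the sampled relations, which makes the computation cheap enough.

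Put $U=2^{L+4}$ and $\eta=\delta/U$, so that $16N\le U\le32N$. Form the matrix whose rows are the sampled vectors $w(q)$. Its rows have $\ell_1$-norm at most $12N\le U$. Therefore all its minors have absolute value at most $U^D$.

Choose a random prime $P_0\in[N^{12},2N^{12}]$. Gaussian elimination modulo $P_0$ finds a largest square submatrix $B$ that is invertible modulo $P_0$, in $O(D^3L^8)$ time. After reordering coordinates, write the corresponding rows as $[B\ B']$.

These rows form a basis of $W$ unless $P_0$ divides one fixed nonzero minor of maximum order. That minor has $O(N)$ prime factors in the range, so this event has probability $O(N^{-9})$. We treat it as a failure of the dictionary. It does not affect the time bounds.

Let $\tau=[B\ B']\,g/\eta$. By (6), $\|\tau\|_\infty\le18NU$. Choose the following integers independently and uniformly from $[0,U^{D+10})$:

- the coordinates of a vector $\xi$, indexed by the columns of $B'$;
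- a number $\zeta_{\hat\imath}$ for each row root;
- a number $\zeta'_{\hat\jmath}$ for each column root.

For the analysis, define
$$\tilde g=\bigl(B^{-1}(\tau-B'\xi),\ \xi\bigr),\qquad\sigma(q)=\zeta_{\hat\imath}+\zeta'_{\hat\jmath}+\langle v(q),\tilde g\rangle+e(q)/\eta.$$

**Lemma 10.** If $q$ and $q'$ are related, then $\sigma(q)-\sigma(q')=(s(q)-s(q'))/\eta$. Otherwise,
$$\Pr\bigl[|\sigma(q)-\sigma(q')|\le11U\bigr]=O(N^{-9}).$$

*Proof.* We have $[B\ B']\tilde g=\tau$. So $\langle w,\tilde g\rangle=\langle w,g\rangle/\eta$ for every $w\in W$, and the first claim follows from (5).

For the second claim, note that $\sigma(q)-\sigma(q')$ is an affine function of the random integers. We show that some coefficient has absolute value at least $U^{-D}$.

If the root pairs differ, one of the root variables has coefficient $\pm1$. Otherwise, write $v(q)-v(q')$ as a row vector $(w_1,w_2)\notin W$. The coefficient vector of $\xi$ is $w_2-w_1B^{-1}B'$. It is nonzero, since otherwise $(w_1,w_2)=w_1B^{-1}[B\ B']$ would lie in $W$. Its coordinates are integer multiples of $1/\det B$, and $|\det B|\le U^D$.

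Fix all variables except one with such a coefficient. At most $22U^{D+1}+1$ of its $U^{D+10}$ values give $|\sigma(q)-\sigma(q')|\le11U$. ∎

**Lemma 11.** In $O(D^3L^2)$ time we can compute $\bar g\in\mathbb Z^D$, with $O(DL)$-bit coordinates, such that $\|\bar g-\tilde g\|_\infty\le2$.

*Proof.* Put $Q=U^{D+1}$. Compute $\lfloor Q\tau\rfloor$ from the numbers (6) by doubling and long division, in $O(DL)$ steps per coordinate. Then solve the integer system
$$Bz=\lfloor Q\tau\rfloor-QB'\xi$$
exactly over $\mathbb Q$. The entries of $B^{-1}$ have absolute value at most $U^D$. So each coordinate of $z/Q$ is within $DU^D/Q\le1$ of the corresponding coordinate of $\tilde g$. We take $\bar g=(\lfloor z/Q\rfloor,\xi)$.

To solve the system we use Dixon's lifting method [4]. Compute $B^{-1}$ modulo $P_0$, and let $c_0$ be the right-hand side. Iterate
$$d_k=B^{-1}c_k\bmod P_0,\qquad c_{k+1}=(c_k-Bd_k)/P_0.$$
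Then $\sum_{l<k}d_lP_0^{\,l}\equiv z\pmod{P_0^k}$. The coordinates of $c_k$ have $O(DL)$ bits, so each iteration takes $O(D^2)$ word operations.

By Cramer's rule, the coordinates of $z$ have numerators and denominators of $O(DL)$ bits. After $O(D)$ iterations, rational reconstruction by the extended Euclidean algorithm recovers each coordinate in $O(D^2L^2)$ bit operations. ∎

Define integer labels
$$\bar x_i=\zeta_{\hat\imath}+\langle b_i,\bar g\rangle+\lfloor e'_i/\eta\rfloor,\qquad\bar y_j=\zeta'_{\hat\jmath}+\langle a_j,\bar g\rangle+\lfloor e_j/\eta\rfloor,$$
and put $\bar s(q)=\bar x_i+\bar y_j$. By (5) and Lemma 11,
$$|\bar s(q)-\sigma(q)|\le12N+2\le U.\tag{8}$$
If $q$ is good, then $|s(q)-s(q^*)|\le2\delta=2U\eta$. Lemma 10 and (8) then give
$$|\bar s(q)-\bar s(q^*)|\le4U.\tag{9}$$

### 5.5 Hashing

We finish with additive hashing, as in algorithms for integer 3SUM [2]. Choose a fresh random prime $P\in[N^{12},2N^{12}]$. Compute and store all residues $\bar x_i\bmod P$ and $\bar y_j\bmod P$. If we first reduce $\bar g$ modulo $P$, this takes $O(D^2+n(D+L))$ time, including the long divisions.

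Divide $\{0,\dots,P-1\}$ into *buckets* of $U$ consecutive residues, with the last bucket possibly shorter. Insert each representative $q^*$ into the $O(1)$ buckets that contain a residue of one of
$$\bar s(q^*)-4U,\ \dots,\ \bar s(q^*)+4U.$$
Keep at most $13$ representatives in each bucket, and store the nonempty buckets in a static hash table.

To answer a query $q$, compute $\bar s(q)\bmod P$ and look up its bucket. Test $s(q)$ against the interval of each representative stored there. Return the interval that contains $s(q)$, or "none" if there is no such interval. This takes $O(1)$ time and never returns a wrong interval. By (9), every good entry is answered correctly unless some bucket overflowed.

**Overflow is unlikely.** If two representatives $q,q'$ share a bucket, then $\bar s(q)-\bar s(q')$ is congruent modulo $P$ to an integer of absolute value at most $9U$.

- If $|\bar s(q)-\bar s(q')|>9U$, then $P$ must divide one of $O(N)$ nonzero integers, each with $O(NL)$ bits. Only $O(N^2)$ primes in the range do so. This has probability $O(N^{-9})$.
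- If $|\bar s(q)-\bar s(q')|\le9U$, then $|\sigma(q)-\sigma(q')|\le11U$ by (8). By Lemma 10, this has probability $O(N^{-9})$ for unrelated entries. For related entries it implies $|s(q)-s(q')|\le11\delta$.

Take a union bound over all pairs. With probability $1-O(N^{-7})$, the representatives in each bucket are pairwise related, and their values lie in a range of length $11\delta$.

Related representatives have the same column class, so distinct ones lie in distinct intervals of $\mathcal P$. At most $13$ disjoint intervals of length at least $\delta$ meet a range of length $11\delta$. Hence no bucket overflows.

### 5.6 Total cost

The failure events of Sections 5.4 and 5.5 contribute $O(1)$ misses in expectation. All other misses are counted by (7).

The expected construction time is
$$O\bigl(mL^{33}+nL\,\mathbb ED+mn/L^7+L^{9}\,\mathbb ED^3+L^{20}\bigr).$$
By Lemma 8 and $n\ge m\ge L^{240}$, this is $O(mn/L^7)$. This proves Proposition 3 and completes the proof of Theorem 1. ∎

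## 6. What remains open

We do not obtain $O(n^2)$ time. The factor $\log\log n$ arises in searching a list of scales, in using a hint, and in sorting the blocks. Everything else takes $O(N)$ expected time.

The algorithm is randomized, and it compares general integer combinations of the inputs. It remains open whether $o(n^2\log n)$ time is possible deterministically, or with comparisons only between two sums $x_i+y_j$.
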